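\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pd}{\mathbf{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\An}{\mathbb{A}}

\begin{document}

\title{The planar random field Ising model with arbitrary disorder,\\ uniformly down to zero temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Ising model on $\Z^2$ in an i.i.d.\ random field whose law is not a point mass. If the law has atoms, the ground states can be exponentially degenerate, and the Gibbs measure at zero temperature is the uniform measure on them. We prove that the influence of the boundary condition decays at least polynomially, uniformly in the temperature and including zero temperature. No moment, symmetry or continuity assumption is made. In particular, the zero-temperature Gibbs state is unique and is the limit of the states at positive temperature. If the law consists of finitely many atoms and a H\"older continuous part, the decay is exponential, again uniformly in the temperature.

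For Gaussian fields these bounds are known from \cite{AP,DX,AHP}.
\end{abstract}

\section{Introduction}
\subsection{The question and an overview of the results}

We study the effect of boundary conditions on the two-dimensional random field Ising model. That this effect dies out in large volumes is known as the \textit{Imry--Ma phenomenon} or the \textit{rounding effect} \cite{IM}. Let $(h_v)_{v\in\Z^2}$ be independent with common law $\nu$. Let $\mu^\pm_{\La_N,\beta}$ be the Ising measures on $\La_N=[-N,N]^2\cap\Z^2$ with field $h$, coupling $J>0$, inverse temperature $\beta$ and plus or minus boundary condition. We ask how fast
\begin{align}\label{problem}
m(N,\beta):=\EE\left[\mu^+_{\La_N,\beta}(\sigma_0=1)-\mu^-_{\La_N,\beta}(\sigma_0=1)\right]
\end{align}
tends to zero as $N\to\infty$, and whether the rate deteriorates as $\beta\to\infty$.
\medskip

Aizenman and Wehr \cite{AW} proved convergence to zero, without a rate, for a wide class of laws. For \textit{Gaussian} fields a first rate was found in \cite{Cha} and a power law in \cite{AP}. Exponential decay was then proved by Ding and Xia \cite{DX} and by Aizenman, Harel and Peled \cite{AHP}, in the latter paper with constants independent of $\beta$. Before that it was known for strong disorder (see \cite{CJN}), and a critical phase at zero temperature had been suggested \cite{DS}. The proofs in \cite{AP,DX,AHP} shift the field by a small constant, which is an absolutely continuous operation on Gaussian fields. The extension to other laws is among the open questions of \cite{AP}.
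\medskip

For laws with \textit{atoms}, zero temperature presents a further difficulty. The zero-temperature conclusion of \cite{AW}, that there is a unique ground-state configuration, is false in general. For instance, a spin with zero field is free if two of its neighbours have fields above $4J$ and two have fields below $-4J$. For the bimodal law $\frac12(\delta_{h_0}+\delta_{-h_0})$ with $h_0<4J$, numerical work finds a positive ground-state entropy, even when $h_0/J$ is irrational \cite{Har,BD}. The measure $\mu^\pm_{\La_N,\infty}$ is then uniform on exponentially many configurations, which obey random hard constraints. A comparison of energies cannot distinguish these configurations, so it does not exclude an order created by entropy. To our knowledge, even $m(N,\infty)\to0$ has not been proved for the bimodal law at weak disorder.

\smallskip
\textbf{Arbitrary fields:} Theorem \ref{power} covers every law $\nu$ that is not a point mass, and gives
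\[
\sup_{\beta\in[0,\infty]}m(N,\beta)\le CN^{-\gamma}.
\]

\smallskip
\textbf{Bimodal and mixed fields:} Theorem \ref{expo} covers laws made of finitely many atoms and a H\"older continuous part, such as the bimodal, trimodal and diluted Gaussian laws. It gives
\[
\sup_{\beta\in[0,\infty]}m(N,\beta)\le Ce^{-cN}.
\]

Three points distinguish this from earlier work.
\begin{itemize}
\item At zero temperature we treat the Gibbs measure itself, with all its entropy. No rule for breaking ties is used.
\item Theorem \ref{power} puts no condition on $\nu$. It allows infinitely many atoms, singular continuous parts and arbitrarily heavy tails.
\item Energy and entropy are measured by a single weight, for which the basic inequalities hold with constants independent of $\beta$.
\end{itemize}

There are two limitations. For a completely general law we obtain only a power law at $\beta=\infty$. Also, the proofs use planarity and so need nearest-neighbour interactions.
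\medskip

Related questions concern the size of the correlation length \cite{DW}, general spin systems \cite{DHP} and the disordered hard-core model \cite{ACHP}. In three dimensions, long-range order survives weak disorder \cite{BK}.
\medskip

Section \ref{sec:main} states the results and outlines the proofs. Section \ref{sec:aux} collects the tools common to both theorems. Theorem \ref{power} is proved in Section \ref{sec:power} and Theorem \ref{expo} in Section \ref{sec:expo}.

\subsection{Main results}\label{sec:main}

For finite $\La\subset\Z^2$, let $\partial\La$ be its outer vertex boundary and $E(\La)$ the set of edges with an endpoint in $\La$. Put
\[
H^\pm_\La(\sigma):=-J\sum_{uv\in E(\La)}\sigma_u\sigma_v-\sum_{v\in\La}h_v\sigma_v,\qquad\sigma\in\{-1,1\}^\La,
\]
where $\sigma=\pm1$ on $\partial\La$. For $\beta<\infty$ the measure $\mu^\pm_{\La,\beta}$ is proportional to $e^{-\beta H^\pm_\La}$. Its limit $\mu^\pm_{\La,\infty}$ is the uniform measure on the minimisers of $H^\pm_\La$. The symbols $\PP$ and $\EE$ refer to the field.

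The first theorem concerns \textit{arbitrary fields}.

\begin{thm}\label{power}
Let $J>0$ and suppose that $\nu$ is not a point mass. There are $C,\gamma>0$ such that
\[
m(N,\beta)\le CN^{-\gamma}\qquad\text{for all }N\ge1\text{ and }\beta\in[0,\infty].
\]
\end{thm}

The second theorem gives \textit{exponential decay}.

\begin{thm}\label{expo}
Suppose in addition that $\nu=\nu_a+\nu_c$, where $\nu_a$ has finite support and, for some $C_0,\theta>0$,
\[
\nu_c([x,x+t])\le C_0t^\theta\qquad\text{for all }x\in\mathbb{R},\ t>0.
\]
Either part may vanish. Then there are $C,c>0$ such that
\[
m(N,\beta)\le Ce^{-cN}\qquad\text{for all }N\ge1\text{ and }\beta\in[0,\infty].
\]
\end{thm}

\begin{rem}
Define Gibbs states at $\beta=\infty$ by requiring that, given the spins outside a finite set, the spins inside are uniform on the minimisers. On $\La_N$ every Gibbs state lies stochastically between $\mu^-_{\La_N,\beta}$ and $\mu^+_{\La_N,\beta}$. So for each $\beta\in[0,\infty]$ the Gibbs state $\mu_\beta$ is almost surely unique, and the mean of $\operatorname{Cov}_{\mu_\beta}(\sigma_u,\sigma_v)$ is at most $m(\|u-v\|_\infty-1,\beta)$.
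\end{rem}

\begin{rem}
Almost surely, any choice of Gibbs states $\mu_\beta$ converges to $\mu_\infty$ as $\beta\to\infty$. Indeed, for an increasing local event $F$, all limit points of $\mu_\beta(F)$ lie between $\mu^-_{\La_N,\infty}(F)$ and $\mu^+_{\La_N,\infty}(F)$. Both bounds tend to $\mu_\infty(F)$ as $N\to\infty$.
\end{rem}

\begin{rem}
Theorem \ref{expo} needs no arithmetic condition on $J$ and the atoms. Its extra hypothesis is used only in Step 5 of Section \ref{sec:expo}. Without it, the other steps give exponential decay on a length scale at most $\exp(C\sqrt{\log(2+\beta J)})$.
\end{rem}

We expect Theorem \ref{expo} to hold for every law that is not a point mass, but we have not proved this.
\medskip

\textbf{Outline of the proofs:} Let $d_v$ be the effect of the boundary condition on the spin at $v$, and put $w_v=-\log(1-d_v)$. If $v$ is influenced only through entropy, then $w_v$ is comparable to $d_v$. If the influence is rigid, then $w_v$ is of the order of $\beta$ times an energy gap. For a fixed field, the disagreement percolation of \cite{AHP} is positively associated. This gives
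\[
\text{surface tension}\ \le\ \text{sum of $w_v$ over any cut}.
\]
In the other direction, changing the field at $v$ changes the free energy difference by at least $cw_v$. Neither inequality involves $\beta$.

The Gaussian shift is replaced by a tilt of a Bernoulli component of the field. With positive probability, the tilt makes the total weight in a box much smaller than the side length times the surface tension. This cannot happen if the box is filled with circuits that carry the boundary condition inwards (Proposition \ref{key}). Together with the Russo--Seymour--Welsh theorem of \cite{KST}, this shows that $m$ drops by a fixed factor on every scale, which is Theorem \ref{power}.

For Theorem \ref{expo} we follow \cite{DX,AHP} in showing that disagreement paths are tortuous in the sense of \cite{AB}. An iteration over scales then gives $m(N,\beta)\le C(1+\beta J)e^{-c(\log N)^2}$. Finally, after a tiny change of $J$ and of the atoms, $\beta=\infty$ can be replaced in $\La_N$ by a power of $N$.

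\section{Auxiliary results}\label{sec:aux}

We write $\La_N(v)=v+\La_N$ and $S_N(v)=\{u:\|u-v\|_\infty=N\}$, and $S_N=S_N(0)$. Paths and circuits are nearest-neighbour unless stated otherwise.

A bound on $m(N,\beta)$ that is uniform in $\beta<\infty$ extends to $\beta=\infty$. We therefore take $\beta<\infty$, rename $(\beta J,\beta h)$ as $(J,h)$, and drop $\beta$ from the notation. Thus $J$ is a free parameter until Step 5 of Section \ref{sec:expo}. The case $J\le1/16$ is settled by (\ref{hightemp}) below, and everywhere else we assume $J\ge1/16$.

\subsection{Bernoulli decomposition and a change of measure}

The following is a form of the decomposition in \cite{AGKW}.

\begin{lemma}\label{bern}
If $\nu$ is not a point mass, there is $\kappa\in(0,1/2]$ such that the field can be realised as
\begin{align}\label{B}
h_v=a_v+\xi_v(b_v-a_v),\qquad b_v-a_v\ge\kappa J.
\end{align}
Here the pairs $(a_v,b_v)$ are i.i.d., and the $\xi_v$ are i.i.d.\ Bernoulli variables, independent of these pairs, with parameter $p\in[\kappa,1-\kappa]$.
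\end{lemma}

\begin{proof}
Choose $x$ with $\PP(h_v<x)>0$ and $p:=\PP(h_v>x)>0$. Let $G_0$ and $G_1$ be the quantile functions of $h_v$ conditioned on $h_v\le x$ and on $h_v>x$. Choose $t_0\in(0,1)$ with $G_0(t_0)<x$. Then
\[
G_1(t)-G_0(t)\ge\min\{x-G_0(t_0),\,G_1(t_0)-x\}>0\qquad\text{for all }t\in(0,1).
\]
Let $(a_v,b_v)$ be the value of $(G_0,G_1)$ at a uniform random point.
\end{proof}

Condition (\ref{B}) is unchanged when $J$ and $h$ are multiplied by $\beta$. From now on, constants $c,C>0$ depend only on $\kappa$, and in particular not on $J$. For a function $f$ of the field, $\Delta_vf$ denotes its value at $h_v=b_v$ minus its value at $h_v=a_v$.

Part (b) of the next lemma replaces the Gaussian anti-concentration bound of \cite{AP}. The device of changing jump intensities in place of a shift, and paying by H\"older's inequality, is used for L\'evy processes in \cite{AKS}.

\begin{lemma}\label{tilt}
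Let $f$ be a non-decreasing function of $(\xi_v)_{v\in Q}$ with $\max f-\min f\le T$, and let $X=\sum_{v\in Q}\Delta_vf$.
\begin{enumerate}[(a)]
\item For every constant $y$ we have $\EE X\le C|Q|^{1/2}\|f-y\|_2$. In particular, $\EE X\le C|Q|^{1/2}T$.
\item If $K\ge1$ and $|Q|^{1/2}\ge4K/\kappa$, then $\PP(X\le|Q|^{1/2}T/K)\ge\frac14e^{-CK^2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $p(1-p)\EE X=\EE[(f-y)\sum_v(\xi_v-p)]$, so (a) follows from the Cauchy--Schwarz inequality.

For (b), let $\PP_q$ be the product measure with parameter $q$. Russo's formula gives $\frac{d}{dq}\EE_qf=\EE_qX$. Hence some $q\in[p,p+2K|Q|^{-1/2}]$ has $\EE_qX\le|Q|^{1/2}T/(2K)$. The event $F$ in (b) then satisfies $\PP_q(F)\ge1/2$, and
\[
\frac14\le\PP_p(F)\,\EE_p\Bigl[\Bigl(\frac{d\PP_q}{d\PP_p}\Bigr)^2\Bigr]=\PP_p(F)\Bigl(1+\frac{(q-p)^2}{p(1-p)}\Bigr)^{|Q|}\le\PP_p(F)\,e^{CK^2}.\qedhere
\]
\end{proof}

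\subsection{Disagreement percolation and surface tension}

Fix the field. Let $Z^\pm_\La$ be the partition functions, and define
\[
d^\La_v:=\mu^+_\La(\sigma_v=1)-\mu^-_\La(\sigma_v=1),\qquad w^\La_v:=-\log(1-d^\La_v),\qquad\tau_\La:=\log\frac{Z^+_\La}{Z^-_\La}.
\]
Both $d^\La_v$ and $w_v^\La$ are non-increasing in $\La$, and $\partial\tau_\La/\partial h_v=2d^\La_v$.

Under $\Pd_\La$, let $\sigma\sim\mu^+_\La$ and $\sigma'\sim\mu^-_\La$ be independent, and let $(\eta_e)_{e\in E(\La)}$ be independent Bernoulli variables with parameter $1-e^{-4J}$. An edge $e=uv$ is \textit{open} if
\[
\sigma_u=\sigma_v=1,\qquad\sigma'_u=\sigma'_v=-1,\qquad\eta_e=1.
\]
Let $D_\La$ be the set of vertices joined to $\partial\La$ by an open path. An open path in $D_\La$ is a \textit{disagreement path}. Configurations are ordered by the coordinatewise order on $(\sigma,-\sigma',\eta)$. For a box $Q\subset\La$ not adjacent to $\partial\La$, the \textit{surface tension} is
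\[
T(Q,\La):=-\log\Pd_{\La\setminus Q}(\text{no open path joins $Q$ to $\partial\La$}).
\]
It depends only on the field in $\La\setminus Q$.

Parts (c) and (d) below are versions of identities in \cite{AP,AHP}, which build on the cluster swapping of \cite{vdB,She}.

\begin{lemma}\label{dis}
\begin{enumerate}[(a)]
\item The measure $\Pd_\La$ is positively associated.
\item Let $U_1,\dots,U_k\subset\La$ be pairwise disjoint and non-adjacent. Then $\Pd_\La$ can be coupled with independent samples of $\Pd_{U_1},\dots,\Pd_{U_k}$, the $i$-th of which dominates the configuration in $U_i$. Every disagreement path contained in $U_i$ is then a disagreement path of the $i$-th sample.
\item $\Pd_\La(v\in D_\La)=d^\La_v$.
\item As a function of $(h_v)_{v\in Q}$, the oscillation of $\tau_\La$ equals $T(Q,\La)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from the FKG inequality for each of the three independent factors. Part (b) follows from the Markov property and monotonicity in the boundary condition, since an open path from $U_i$ to $\partial\La$ must reach $\partial U_i$.

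Put $s=(\sigma+\sigma')/2$ and $t=(\sigma-\sigma')/2$. The weight of $(\sigma,\sigma')$ is
\[
\exp\Bigl(2J\sum_{uv}s_us_v+2\sum_vh_vs_v\Bigr)\exp\Bigl(2J\sum_{uv}t_ut_v\Bigr).
\]
Given $s$, therefore, $t$ is a zero-field Ising model on $\{s=0\}$ with coupling $2J$ and plus boundary condition. The edges $e=uv$ with $t_u=t_v\ne0$ and $\eta_e=1$ form its Edwards--Sokal percolation, and the boundary cluster is $D_\La$. So $\Pd_\La(v\in D_\La)$ equals the mean of $t_v$, which is $d_v^\La$. This proves (c).

Let $Z^{ab}$ be the partition function on $\La\setminus Q$ with spins $a$ on $Q$ and $b$ on $\partial\La$. Sending the field in $Q$ to $\pm\infty$ shows that the oscillation in (d) is
\[
\log\frac{Z^{++}Z^{--}}{Z^{-+}Z^{+-}}.
\]
Expand both products in $s$ and $t$. They differ only in that $t=1$ on $Q$ in the numerator and $t=-1$ on $Q$ in the denominator. For each $s$, this change multiplies the partition function of $t$ by the Edwards--Sokal probability that $Q$ is not joined to $\partial\La$. This proves (d).
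\end{proof}

By (c) we have $0<w^\La_v\le16J$, because $v\notin D_\La$ when $\eta$ vanishes on the four edges at $v$. Counting self-avoiding paths also gives
\begin{align}\label{hightemp}
m(N)\le(3/4)^N\qquad\text{if }J\le1/16.
\end{align}
The events $\{v\notin D_\La\}$ are decreasing. So (a) and (c) give, for every decreasing event $\mathcal{E}$ and every $F\subset\La$,
\begin{align}\label{fkg}
\Pd_\La(\mathcal{E},\ F\cap D_\La=\emptyset)\ge\Pd_\La(\mathcal{E})\exp\Bigl(-\sum_{v\in F}w^\La_v\Bigr).
\end{align}
In particular, if $F\subset\La\setminus Q$ meets every path from $Q$ to $\partial\La$, then
\begin{align}\label{cut}
T(Q,\La)\le\sum_{v\in F}w^{\La\setminus Q}_v.
\end{align}

\subsection{The effect of the field at one site}

The next lemma bounds $\Delta_v\tau_\La$ from below. When circuits are present, the bound uses the larger weight that belongs to a nearby boundary.

\begin{lemma}\label{site}
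Let $U=\La_r(v)\subset\La$ and $e_v:=(d^U_v-2d^\La_v)_+$.
\begin{enumerate}[(a)]
\item $\Delta_v\tau_\La\ge c\,w^\La_v$.
\item Suppose that, for every value of $h_v$ in $[a_v,b_v]$, the vertex $v$ is surrounded by a plus circuit in $U$ with $\mu^+_\La$-probability at least $0.9$, and by a minus circuit in $U$ with $\mu^-_\La$-probability at least $0.9$. Then $\Delta_v\tau_\La\ge c\,(w^U_v-3e_v)$.
\item If $v$ is surrounded by a disagreement circuit in $U$ with $\Pd_\La$-probability at least $1/2$, then $e_v=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $d^\La(t)$ and $w^\La(t)$ for the values at $v$ when $h_v$ is replaced by $t$. Let $\phi(x)=1/(1+e^{-2x})$. There are $g^-\le g^+$, independent of $t$, such that $\mu^\pm_\La(\sigma_v=1)=\phi(t+g^\pm)$. Thus
\[
d^\La(t)=\int_{g^-}^{g^+}\phi'(t+x)\,dx,\qquad1-d^\La(t)=\phi(-t-g^+)+\phi(t+g^-).
\]
The functions $\log\phi'$ and $\log\phi$ are $2$-Lipschitz, and hence so are $\log d^\La(t)$ and $w^\La(t)$. Since $b_v-a_v\ge\kappa/16$,
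\begin{align}\label{thermal}
\Delta_v\tau_\La=2\int_{a_v}^{b_v}d^\La(t)\,dt\ge c\,d^\La_v.
\end{align}

We prove (b). If $w^U_v\le2$, then $w^U_v\le3d^U_v\le6d^\La_v+3e_v$, and (\ref{thermal}) suffices. Suppose $w^U_v>2$. There is an interval $I\subset[a_v,b_v]$ with endpoint $h_v$ and length
\[
\min\{w^U_v/4,\ \kappa J\}\ge\kappa w^U_v/16.
\]
On $I$ we have $w^U(t)>1$, so $d^U(t)>0.6$. Conditioning on the outermost plus circuit in $U$ around $v$ gives
\[
\mu^+_\La(\sigma_v=1)\ge0.9\,\mu^+_U(\sigma_v=1)\ge\mu^+_U(\sigma_v=1)-0.1.
\]
The same holds with all signs reversed. Hence $d^\La(t)>0.4$ on $I$, and (b) follows. The same two cases with $\La$ in place of $U$ prove (a), and need no circuits.

For (c), let $\Gamma$ be the outermost open circuit in $U$ around $v$. If $v$ is surrounded by a disagreement circuit in $U$, then $\Gamma\subset D_\La$. The circuit $\Gamma$ and the event $\Gamma\subset D_\La$ are determined by the configuration on and outside $\Gamma$. Given this, the configuration on the set $V\subset U$ of vertices inside $\Gamma$ has law $\Pd_V$. So $v$ is joined to $\Gamma$ with conditional probability $d^V_v\ge d^U_v$. Therefore $d^\La_v\ge d^U_v/2$.
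\end{proof}

\subsection{Circuits cannot be too likely}

For integers $n,r\ge1$ put
\[
L=7nr,\qquad Q=\La_L,\qquad\La=\La_{2L}.
\]
Let $\CC^+$, $\CC^-$ and $\CC$ be the events that every $v\in Q$ is surrounded, within $\La_r(v)$, by a plus circuit, a minus circuit and a disagreement circuit, respectively. Both theorems rest on the following statement.

\begin{prop}\label{key}
There are $n$ and $\eps>0$, depending only on $\kappa$, such that for all $r\ge1$:
\begin{enumerate}[(a)]
\item $\EE\Pd_\La(\CC)<1-\eps$;
\item if $\EE\mu^+_\La(\CC^+)\ge1-\eps$ and $\EE\mu^-_\La(\CC^-)\ge1-\eps$, then $m(3L)<(1-\eps)m(r)$.
\end{enumerate}
\end{prop}

\begin{proof}
We choose $n$ and $\eps$ at the end; the constants $c,C$ do not depend on them. Suppose that (a) or (b) fails. In either case $q^\pm:=\mu^\pm_\La(\CC^\pm)$ satisfies $\EE q^\pm\ge1-\eps$. We derive incompatible bounds on
\[
X:=\sum_{v\in Q}\Delta_v\tau_\La.
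\]

\paragraph*{Step 1: The surface tension.}
Put
\[
W_v:=w_v^{\La_r(v)},\qquad Y_z:=\min_{r\le j<2r}\ \sum_{v\in S_j(z)}W_v.
\]
The $Y_z$ are positive and identically distributed, and $Y_z$ depends only on the field in $\La_{3r-1}(z)$. Choose $y>0$ with
\[
\PP(Y_0>y)\le\frac1{352n}\le\PP(Y_0\ge y).
\]
Set $\bar y:=\EE\min\{Y_0,y\}\ge y/(352n)$ and $\Xi:=rn^2\bar y$.

The set $\mathcal{Z}=r\Z^2\cap S_{L+4r}$ has at most $88n$ points. Let $G$ be the event $\sum_{z\in\mathcal{Z}}Y_z\le352n\bar y$. With probability at least $3/4$, no $Y_z$ with $z\in\mathcal{Z}$ exceeds $y$. Markov's inequality for the truncated sum then gives $\PP(G)\ge1/2$. The event $G$ depends only on the field outside $\La_{L+r}$.

A path from $Q$ to $\partial\La$ comes within $\ell^\infty$-distance $r/2$ of some $z\in\mathcal{Z}$, and so meets every $S_j(z)$ with $r\le j<2r$. On these sets $w_v^{\La\setminus Q}\le W_v$. Applying (\ref{cut}) to the union of the minimising sets gives $T(Q,\La)\le352n\bar y$ on $G$.

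\paragraph*{Step 2: Upper bounds on $X$.}
Condition on everything except $(\xi_v)_{v\in Q}$, and apply Lemma \ref{tilt} to $\tau_\La$, using Lemma \ref{dis}(d). Since $|Q|^{1/2}\le15nr$, we get
\begin{align}\label{Xup}
\EE[X;G]\le C\,\Xi,\qquad\PP\bigl(X\le5280\,\Xi/K\bigr)\ge\tfrac18e^{-CK^2}\quad\text{for }1\le K\le\kappa n.
\end{align}

\paragraph*{Step 3: The error terms.}
Let $e_v$ be as in Lemma \ref{site}. We claim that
\begin{align}\label{err}
\PP\Bigl(\sum_{v\in Q}e_v>\sqrt\eps\,\Xi\Bigr)\le C\sqrt\eps.
\end{align}
If (a) fails, then $\Pd_\La(\CC)\ge1/2$ with probability at least $1-2\eps$. On this event all $e_v$ vanish, by Lemma \ref{site}(c).

If (b) fails, then for $v\in Q$
\[
\EE e_v\le\EE\bigl[d_v^{\La_r(v)}-d^\La_v\bigr]\le m(r)-m(3L)\le\eps\,m(r).
\]
The variable $d_v^{\La_r(v)}$ is independent of $G$, so $\EE[d^\La_v;G]\ge(\frac12-\eps)m(r)$. Together with (\ref{thermal}) and (\ref{Xup}), this yields $|Q|\,m(r)\le C\,\Xi$ for $\eps\le1/4$. Hence $\EE\sum_{v\in Q}e_v\le C\eps\,\Xi$, and (\ref{err}) follows.

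\paragraph*{Step 4: A lower bound on $X$.}
Call $v\in Q$ \textit{pivotal} if $|\Delta_vq^+|+|\Delta_vq^-|>0.05$. The functions $q^\pm$ are monotone in the field, and $\EE(1-q^\pm)^2\le\eps$. By Lemma \ref{tilt}(a) and Jensen's inequality, the expected number of pivotal vertices is at most $Cnr\sqrt\eps$. So with probability at least $1-Cn\sqrt\eps$, both $q^\pm\ge0.95$ and there are at most $r/2$ pivotal vertices. On this event Lemma \ref{site}(b) applies to every non-pivotal $v\in Q$.

Consider the $n^2$ points $z\in7r\{0,\dots,n-1\}^2$. The sets $S_j(z)$ with $r\le j<2r$ are disjoint subsets of $Q$. For each $z$, at least $r/2$ of them contain no pivotal vertex. Therefore
\[
X\ge c\Bigl(\frac r2\sum_zY_z-3\sum_{v\in Q}e_v\Bigr).
\]
These $Y_z$ are independent. The sum of the $\min\{Y_z,y\}$ has mean $n^2\bar y$ and variance at most $n^2y\bar y\le352n^3\bar y^2$. By Chebyshev's inequality it is at least $n^2\bar y/2$ with probability at least $1-1408/n$. With (\ref{err}) we conclude that, for $\eps\le1/576$ and some $c_1=c_1(\kappa)>0$,
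\[
\PP(X<c_1\Xi)\le1408/n+Cn\sqrt\eps.
\]
Fix $K>\max\{1,5280/c_1\}$, then take $n$ large, and then $\eps$ small. This contradicts (\ref{Xup}).
\end{proof}

\subsection{Two percolation lemmas}

Let $\mathcal{S}_\rho$ be the event that a plus path crosses $[-\rho,\rho]\times[-3\rho,3\rho]$ from left to right. Let $\mathcal{L}_\rho$ be the same event for $[-3\rho,3\rho]\times[-\rho,\rho]$.

We use Theorem 1 of \cite{KST}. It gives an increasing homeomorphism $\psi$ of $[0,1]$ with the following property. For every positively associated bond percolation on $\Z^2$ that is invariant under the lattice symmetries, and every $\rho\ge1$, the probability of crossing the second rectangle is at least $\psi$ of the probability of crossing the first. We need a version for finite boxes.

\begin{lemma}\label{rsw}
For every $\eps_1>0$ and every integer $B'\ge3$ there are $\delta>0$ and an integer $B\ge B'$ such that, for all integers $\rho\ge1$,
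\[
\EE\mu^+_{\La_{2B\rho}}(\mathcal{S}_\rho)\ge1-\delta\quad\Longrightarrow\quad\EE\mu^+_{\La_{B'\rho}}(\mathcal{L}_\rho)\ge1-\eps_1.
\]
The constants $\delta$ and $B$ do not depend on $J$ or $\nu$.
\end{lemma}

\begin{proof}
Let $\lambda>0$, $B\ge\max\{8,B',\sqrt\lambda\}$ and $R=B\rho$. Mark each $x\in\Z^2$ independently with probability $\lambda/R^2$, and fix the spins on $S_R(x)$ to be plus for every marked $x$. Let $\mu^*$ be the infinite-volume plus state with these spins fixed. Let $P^*$ be its average over the field and the marks.

The state $\mu^*$ is positively associated, and it is stochastically increasing in the field and in the marks. By Harris' inequality, $P^*$ is positively associated. It is also invariant under the lattice symmetries. So \cite{KST} applies to the edges with two plus endpoints.

With probability at least $1-e^{-\lambda}$ some $x$ with $\|x\|_\infty\le R/2$ is marked. Then $\La_{3\rho}\subset\La_{R-1}(x)\subset\La_{2R}$, so $\mu^*$ dominates $\mu^+_{\La_{2R}}$ on $\La_{3\rho}$. Hence $P^*(\mathcal{S}_\rho)\ge(1-e^{-\lambda})(1-\delta)$.

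With probability at least $1-C\lambda B'/B$ no spin in $\La_{B'\rho}$ is fixed. Then $\mu^*$ is dominated there by $\mu^+_{\La_{B'\rho}}$. It follows that
\[
\EE\mu^+_{\La_{B'\rho}}(\mathcal{L}_\rho)\ge\psi\bigl((1-e^{-\lambda})(1-\delta)\bigr)-C\lambda B'/B.
\]
Choose $\lambda$ large and $\delta$ small, and then $B$ large.
\end{proof}

The second lemma is the usual Peierls estimate. A $*$-path in $r\Z^2$ moves by steps of $\ell^\infty$-length $r$. A subset of $r\Z^2$ is \textit{separated} if its points are at mutual $\ell^\infty$-distance at least $9r$.

\begin{lemma}\label{peierls}
Let $\eps_0=(16e)^{-162}$. Suppose that points of $r\Z^2$ are declared bad at random, and that each finite separated set $F$ is entirely bad with probability at most $\eps_0^{|F|}$. Then, with probability at least $1-e^{-k}$, every self-avoiding $*$-path of $k$ points from a given point contains a separated set of at least $k/162$ points that are not bad.
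\end{lemma}

\begin{proof}
There are at most $8^k$ paths. Each contains a separated set of at least $k/81$ points, namely its largest residue class modulo $9r$. At least half of this set is bad with probability at most $2^k\eps_0^{k/162}$.
\end{proof}

\section{Proof of Theorem \ref{power} (arbitrary fields)}\label{sec:power}

We find an integer $A$ and $\eps'>0$, depending only on $\kappa$, such that
\begin{align}\label{drop}
m(A\rho)\le(1-\eps')\,m(\rho)\qquad\text{for all }\rho\ge1.
\end{align}
Since $m$ is non-increasing, (\ref{drop}) and (\ref{hightemp}) prove the theorem.

Take $n$ and $\eps$ from Proposition \ref{key}. Apply Lemma \ref{rsw} with
\[
\eps_1=\frac{\eps}{4(56n+1)^2},\qquad B'=112n,
\]
to obtain $\delta$ and $B$. Put $A=7B$ and $\eps'=\min\{\eps,\delta^{128B}\}$. Suppose that (\ref{drop}) fails for some $\rho$, and let $R=B\rho$.

\paragraph*{Step 1: Short crossings.} We show that
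\begin{align}\label{short}
\EE\mu^+_{\La_{2R}}(\mathcal{S}_\rho)\ge1-\delta.
\end{align}
Let $\An=\La_{7R}\setminus\La_{\rho+1}$, and let $\mathcal{A}$ be the event that a plus path in $\An$ joins $S_{3R}$ to $S_{5R}$. If $0\in D_{\La_{7R}}$, then $\sigma$ has such a path. Lemma \ref{dis}(b) with the sets $\La_\rho$ and $\An$, whose fields are independent, gives
\[
m(A\rho)\le m(\rho)\,\EE\mu^+_\An(\mathcal{A}).
\]
Hence $\EE\mu^+_\An(\mathcal{A})\ge1-\eps'$.

A path from $S_{3R}$ to $S_{5R}$ enters $\La_\rho(x)$ for one of the $32B$ points $x\in\rho\Z^2\cap S_{4R}$. It therefore crosses, in the short direction, one of the four $2\rho\times6\rho$ rectangles that form the frame between $S_\rho(x)$ and $S_{3\rho}(x)$.

The averaged measure $\EE\mu^+_\An$ is positively associated, by the FKG and Harris inequalities. By the square-root trick, one of these $128B$ rectangles is crossed with averaged probability at least $1-(\eps')^{1/(128B)}\ge1-\delta$. The box of radius $2R$ about its centre lies in $\An$. Monotonicity in the domain now gives (\ref{short}).

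\paragraph*{Step 2: Circuits.}
Use the notation of Proposition \ref{key} with $r=4\rho$. Then $L=28n\rho$ and $B'\rho=4L$. We show that
\begin{align}\label{circ}
\EE\mu^+_\La(\CC^+)\ge1-\eps,\qquad\EE\mu^-_\La(\CC^-)\ge1-\eps.
\end{align}
By (\ref{short}) and Lemma \ref{rsw}, $\EE\mu^+_{\La_{4L}}(\mathcal{L}_\rho)\ge1-\eps_1$. Consider the frames around the $(56n+1)^2$ points $x\in\rho\Z^2\cap Q$. For each of their rectangles, $\La$ is contained in the box of radius $4L$ about the centre. So under $\EE\mu^+_\La$ all these rectangles are crossed in the long direction with probability at least $1-\eps$.

On this event each frame contains a plus circuit. Every $v\in Q$ is within $\ell^\infty$-distance $\rho/2$ of some $x$, and the circuit in that frame surrounds $v$ within $\La_r(v)$. This proves the first inequality in (\ref{circ}). The second follows by repeating both steps with the minus paths of $\sigma'$.

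\paragraph*{Step 3: Proof of (\ref{drop}).}
We have $3L\le A\rho$ and $r\ge\rho$, so
\[
m(3L)\ge m(A\rho)>(1-\eps')\,m(\rho)\ge(1-\eps)\,m(r).
\]
Together with (\ref{circ}), this contradicts Proposition \ref{key}(b). \qed

\section{Proof of Theorem \ref{expo} (exponential decay)}\label{sec:expo}

Steps 1 to 4 use only (\ref{B}). Step 2 is a self-contained version of the argument on straight runs in \cite{AB}.

\subsection{Tortuosity of disagreement paths}

A \textit{tube} of length $r$, where $r\ge100$ is an integer, is a closed $r\times(r/10)$ rectangle in $\mathbb{R}^2$ of any position and direction. It is \textit{crossed} if it contains a disagreement path whose endpoints are within distance $1$ of its two short sides. Let $A_0=25n$, with $n$ from Proposition \ref{key}. For a tube $\mathcal{R}$, let $U(\mathcal{R})$ be the set of lattice points within $\ell^\infty$-distance $A_0r$ of its centre.

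\paragraph*{Step 1: Tubes.} We show that, for some $\delta=\delta(\kappa)>0$ and every tube,
\begin{align}\label{tube}
\EE\Pd_{U(\mathcal{R})}(\mathcal{R}\text{ is crossed})\le1-\delta.
\end{align}
Use the notation of Proposition \ref{key}, with $r$ the length of $\mathcal{R}$. Choose at most $Cn^2$ points $z\in Q$ such that every $v\in Q$ is within Euclidean distance $r/4$ of one of them.

Around each $z$ build a square frame from two lattice translates of $\mathcal{R}$ and two of its rotation by a right angle. Place their centres within distance $1$ of the four points at distance $0.4r$ from $z$ in the directions of the sides of $\mathcal{R}$. If all four tubes are crossed, the crossings contain a disagreement circuit. It surrounds the disc of radius $r/4$ about $z$ and lies within distance $0.7r$ of $z$. So $\CC$ occurs if all the tubes are crossed.

Each of these tubes $\mathcal{R}'$ satisfies $\mathcal{R}'\cap\Z^2\subset\La\subset U(\mathcal{R}')$. If (\ref{tube}) fails, Lemma \ref{dis}(b) and a union bound give $\EE\Pd_\La(\CC)\ge1-Cn^2\delta$. For small $\delta$ this contradicts Proposition \ref{key}(a).

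\paragraph*{Step 2: Renormalisation.}
An \textit{$r$-step} is a path that ends when it first reaches Euclidean distance at least $r$ from its starting point. For a large integer $M$ put
\[
r_k=M^k,\qquad l_k=M(M+1)^{k-1}.
\]
A disagreement path is \textit{$k$-short} if it is an $r_k$-step with fewer than $l_k$ edges. Let
\[
u_k:=\EE\Pd_{\La_{4r_k}}(\text{a $k$-short path starts in }\La_{r_k}).
\]
Note that $u_1=0$. We show that, for $M$ large depending only on $\kappa$,
\begin{align}\label{renorm}
u_{k+1}\le CM^4u_k^2+CM^5e^{-c\sqrt M}.
\end{align}

Write $r=r_k\ge M$ and $R=Mr$, and work under $\EE\Pd_{\La_{4R}}$. Call $z\in r\Z^2\cap\La_{3R}$ bad if a $k$-short path starts in $\La_r(z)$. By Lemma \ref{dis}(b), the probability that there are two separated bad points is at most $CM^4u_k^2$. Suppose there are none. Then the union $\mathcal{B}$ of the boxes $\La_r(z)$ with $z$ bad has Euclidean diameter at most $15r$.

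Let $\pi$ be a $(k+1)$-short path from $x\in\La_R$ to $y$. Let $\pi_1$ be its part before the first visit to $\mathcal{B}$, and $\pi_2$ its part after the last visit. If there is no visit, take $\pi_1=\pi$ and $\pi_2$ empty. Cut each of $\pi_1$ and $\pi_2$ into consecutive $r$-steps and a remainder. None of these steps is $k$-short, and $l_{k+1}=(M+1)l_k$. So there are at most $M$ of them.

The polygon from $x$ to $y$ through the endpoints of all these pieces has length at most
\[
M(r+1)+2r+(15r+2)\le(M+19)r.
\]
Every vertex $v$ of $\pi_1\cup\pi_2$ is within distance $r+1$ of a vertex of the polygon. Hence
\[
|v-x|+|v-y|\le(M+22)r\le|x-y|+22r.
\]
For large $M$, this ellipse lies within distance $4\sqrt M\,r$ of the line through $x$ and $y$. Moreover, one of $\pi_1,\pi_2$ advances by at least $R/3$ along this line.

Now move $x$ and $y$ to nearest points of $r\Z^2$. This gives one of at most $CM^4$ lines, such that a subpath of $\pi$ stays within distance $5\sqrt M\,r$ of the line and advances by at least $R/4$ along it. On each of these lines fix a doubly infinite sequence of tubes of length $r'=\lceil100\sqrt M\,r\rceil$, with their axes on the line and their centres $3A_0r'$ apart. Then $\pi$ crosses at least $c\sqrt M$ consecutive tubes in one of the sequences.

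There are at most $CM^5$ choices for the line and the first tube. For large $M$, the corresponding sets $U(\cdot)$ are disjoint, non-adjacent subsets of $\La_{4R}$. By Lemma \ref{dis}(b) and (\ref{tube}), the probability of such a family of crossings is at most $CM^5(1-\delta)^{c\sqrt M}$. This proves (\ref{renorm}).

Fix $M$ so large that (\ref{renorm}) gives, by induction, $u_k\le2CM^5e^{-c\sqrt M}\le\eps_0$ for all $k$. With $\alpha_0=\log(1+1/M)/\log M$, we have $l_k\ge r_k^{1+\alpha_0}/2$.

\paragraph*{Step 3: Crossings of an annulus.}
From now on $L$ is any sufficiently large integer. Put
\[
\alpha=\alpha_0/3,\qquad\An=\La_{7L}\setminus\La_L,\qquad\mathbb{M}=\La_{5L}\setminus\La_{3L}.
\]
Let $\mathcal{G}$ be the event that every disagreement path in $\mathbb{M}$ from $S_{3L+1}$ to $S_{5L}$ has at least $\ell:=\lceil L^{1+\alpha}\rceil$ edges. We show that
\begin{align}\label{tort}
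\EE\Pd_\An(\mathcal{G}^c)\le CL^2e^{-\sqrt L}.
\end{align}
Choose $r=r_k\in(\sqrt L/M,\sqrt L]$. Call $z\in r\Z^2$ bad if $\La_{4r}(z)\subset\An$ and a $k$-short path starts in $\La_r(z)$. By Lemma \ref{dis}(b) and Step 2, Lemma \ref{peierls} applies.

Let $\pi$ be a disagreement path across $\mathbb{M}$. The points of $r\Z^2$ nearest to its vertices contain a self-avoiding $*$-path of $\lceil L/r\rceil\ge\sqrt L$ points. Outside an event of probability $CL^2e^{-\sqrt L}$, every such $*$-path contains at least $L/(162r)$ separated points that are not bad.

For all but at most one of these points $z$, the path $\pi$ contains an $r$-step starting in $\La_r(z)$. These steps are disjoint and have at least $l_k$ edges each. So $\pi$ has at least $cLr^{\alpha_0}\ge\ell$ edges, which proves (\ref{tort}).

\subsection{Iteration over scales}

\paragraph*{Step 4: Decay of the weights.}
Let $\omega(N):=\EE w_0^{\La_N}$. We show that
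\begin{align}\label{quasi}
m(N)\le\omega(N)\le CJe^{-c(\log N)^2}.
\end{align}
Write $w_v=w_v^\An$, $D=D_\An$, $T=T(\La_L,\La_{7L})$, $V=\sum_{v\in\mathbb{M}}w_v$ and $\zeta=\Pd_\An(\mathcal{G}^c)$. Call an open path from $\La_L$ to $\partial\La_{7L}$ a \textit{crossing}. We first prove that, for every field,
\begin{align}\label{gain}
T\le C(\log L)\,V/\ell+CJL\zeta.
\end{align}

\textit{Case 1: $\zeta>1/4$.} By (\ref{cut}), $T\le16J|S_{3L}|\le CJL\zeta$.

\textit{Case 2: $\zeta\le1/4$ and $V/\ell<1/8$.} On $\mathcal{G}$, a crossing forces $|D\cap\mathbb{M}|\ge\ell$. The mean of $|D\cap\mathbb{M}|$ is at most $V$. So a crossing has probability at most $\zeta+V/\ell\le3/8$, and $T\le2(\zeta+V/\ell)$.

\textit{Case 3: $\zeta\le1/4$ and $k:=8V/\ell\ge1$.} The $\Pd_\An$-mean of $\sum_{v\in D\cap\mathbb{M}}(1+w_v)$ is at most $2V$. So with probability at least $1/2$, this sum is at most $8V$ and $\mathcal{G}$ occurs.

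On this event, consider the graph of open edges with both ends in $D\cap\mathbb{M}$. For $0\le j<\ell$, let $F_j$ be the set of its vertices at graph distance $j$ from $S_{3L+1}$. The $F_j$ are disjoint, and each meets every crossing. One of them satisfies $\sum_{v\in F_j}(1+w_v)\le k$.

At most $(|\mathbb{M}|+1)^k$ subsets of $\mathbb{M}$ satisfy this inequality. Hence there is a set $F$, depending only on the field, with $\sum_{v\in F}w_v\le k$ and
\[
\Pd_\An(\text{every crossing meets }F)\ge\tfrac12(|\mathbb{M}|+1)^{-k}.
\]
This event is decreasing. If it occurs and $F\cap D=\emptyset$, there is no crossing. By (\ref{fkg}),
\[
T\le\log2+k\log(|\mathbb{M}|+1)+k.
\]
This completes the proof of (\ref{gain}).

For $v\in\mathbb{M}$ we have $\La_L(v)\subset\An$, so $\EE V\le CL^2\omega(L)$. For $v\in\La_L$ we have $\La_{7L}\subset\La_{8L}(v)$. Lemmas \ref{site}(a), \ref{tilt}(a) and \ref{dis}(d) therefore give
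\[
L^2\omega(8L)\le\sum_{v\in\La_L}\EE w_v^{\La_{7L}}\le C\sum_{v\in\La_L}\EE\Delta_v\tau_{\La_{7L}}\le CL\,\EE T.
\]
Inserting (\ref{gain}) and (\ref{tort}), we obtain for $L\ge L_0(\kappa)$
\[
\omega(8L)\le L^{-\alpha/2}\,\omega(L)+Je^{-\sqrt L/2}.
\]
The function $\omega$ is non-increasing and at most $16J$. Iterating along the powers of $8$ gives (\ref{quasi}).

\subsection{Zero temperature and conclusion}

We return to the original parameters $J$, $\nu$ and $\beta$. By (\ref{quasi}) and (\ref{hightemp}),
\begin{align}\label{quasi2}
m(N,\beta)\le C(1+\beta J)\,e^{-c(\log N)^2}\qquad\text{for all }\beta<\infty,
\end{align}
with constants depending only on $\kappa$. Below, constants may also depend on $J$ and $\nu$.

\paragraph*{Step 5: Zero temperature.} We show that, for large $N$,
\begin{align}\label{zero}
m(N,\infty)\le CN^{-2}.
\end{align}
The energy gaps of the model can be arbitrarily small. We enlarge them by changing the parameters while preserving the signs of all relevant integer combinations, in the manner of Frank and Tardos \cite{FT}.

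Let $z_0=J$, let $z_1,\dots,z_k$ be the atoms of $\nu$, and put $z=(z_0,\dots,z_k)$. Let $\mathcal{N}$ be the set of $\mathbf{n}\in\Z^{k+1}$ with $\|\mathbf{n}\|_\infty\le48N^2$. Put $\gamma_1=4/\theta$ and $q=\lceil N^{\gamma_1+3}\rceil$. Consider the following linear system in $(y,s)\in\mathbb{R}^{k+1}\times\mathbb{R}$:
\begin{align*}
&\mathbf{n}\cdot y=0\quad\text{for }\mathbf{n}\in\mathcal{N}\text{ with }\mathbf{n}\cdot z=0,\\
&\mathbf{n}\cdot y\ge1\quad\text{for }\mathbf{n}\in\mathcal{N}\text{ with }\mathbf{n}\cdot z>0,\\
&s\ge1,\qquad\bigl|qy_i-\lfloor qz_i\rfloor s\bigr|\le s\quad\text{for }0\le i\le k.
\end{align*}
It is solved by $(sz,s)$ for large $s$. A minimal face of the solution set is the affine space defined by some of the constraints, taken as equalities. The coefficients are integers bounded by a power of $N$, and there are $k+2$ unknowns. By Cramer's rule there is a solution with $s\le N^{\gamma_2}$, where $\gamma_2$ does not depend on $N$.

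The vector $z'=y/s$ satisfies $\|z'-z\|_\infty\le2/q$. For $\mathbf{n}\in\mathcal{N}$, the numbers $\mathbf{n}\cdot z'$ and $\mathbf{n}\cdot z$ have the same sign, and $|\mathbf{n}\cdot z'|\ge N^{-\gamma_2}$ unless both vanish.

Define a second model with coupling $J'=z_0'$ and field $h'$. If $h_v=z_i$ for some $i\ge1$, put $h'_v=z'_i$. Otherwise put $h'_v=h_v$ and call $v$ \textit{regular}. For large $N$ this model satisfies (\ref{B}) with $\kappa/2$ in place of $\kappa$.

Fix one of the two boundary conditions on $\La_N$, and let $H$ and $H'$ be the two Hamiltonians. Then $\max_\sigma|H(\sigma)-H'(\sigma)|\le CN^{-\gamma_1-1}$. The difference
\[
\min_{\sigma:\,\sigma_v=-1}H(\sigma)-\min_{\sigma:\,\sigma_v=1}H(\sigma)
\]
equals $2h_v$ plus a function of the other fields. By the assumption on $\nu_c$, outside an event of probability $CN^{-2}$ its modulus is at least $N^{-\gamma_1}$ at every regular $v\in\La_N$.

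Assume this, and let $\sigma^*$ minimise $H$. If $\sigma$ differs from $\sigma^*$ at a regular vertex, then $H(\sigma)-H(\sigma^*)\ge N^{-\gamma_1}$, and so $H'(\sigma)-H'(\sigma^*)\ge N^{-\gamma_1}/2$. If it does not, then for some $\mathbf{n}\in\mathcal{N}$
\[
H(\sigma)-H(\sigma^*)=\mathbf{n}\cdot z,\qquad H'(\sigma)-H'(\sigma^*)=\mathbf{n}\cdot z'.
\]
Hence $H$ and $H'$ have the same minimisers. Every other configuration exceeds the minimum of $H'$ by at least $N^{-\gamma_3}$, where $\gamma_3=\max\{\gamma_1+1,\gamma_2\}$.

At inverse temperature $\beta'=N^{\gamma_3+3}$, the Gibbs measure of $H'$ is therefore within total variation distance $2^{|\La_N|}e^{-N^3}$ of the uniform measure on the minimisers of $H$. Applying (\ref{quasi2}) to the second model gives
\[
m(N,\infty)\le C(1+\beta'J')\,e^{-c(\log N)^2}+CN^{-2},
\]
and (\ref{zero}) follows.

\paragraph*{Step 6: A finite-size criterion.}
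Suppose that $\beta<\infty$, $r\ge2$ and
\begin{align}\label{crit}
8r\,m(r,\beta)\le\eps_0.
\end{align}
Call $z\in r\Z^2$ bad if $\La_{4r}(z)\subset\La_N$ and $D_{\La_N}$ meets $S_r(z)$. Since $|S_r(z)|=8r$, Lemma \ref{dis}(b),(c) and (\ref{crit}) show that Lemma \ref{peierls} applies. If $0\in D_{\La_N}$, there is a self-avoiding $*$-path of at least $N/r-5$ bad points starting at the origin. Hence $m(N,\beta)\le e^{5-N/r}$ for all $N$.

By (\ref{zero}) there is $r_*\ge2$ with $8r_*m(r_*,\infty)<\eps_0$. By bounded convergence, $m(r_*,\beta)\to m(r_*,\infty)$ as $\beta\to\infty$. So (\ref{crit}) holds with $r=r_*$ for all $\beta$ larger than some $\beta_*$. By (\ref{quasi2}), it holds with a single value of $r$ for all $\beta\le\beta_*$.

This gives $m(N,\beta)\le Ce^{-cN}$ uniformly in $\beta<\infty$. Letting $\beta\to\infty$ completes the proof. \qed

\end{document}
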